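\documentclass[a4paper,12pt,leqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pp}{\mathfrak p}
\newcommand{\hh}{\mathfrak h}
\newcommand{\FF}{\mathbb F}
\newcommand{\AAA}{\mathbb A}
\newcommand{\KK}{\mathcal K}
\newcommand{\GG}{\mathcal G}
\newcommand{\geom}{\mathrm{geom}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\der}{\mathrm{der}}
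\newcommand{\ad}{\mathrm{ad}}

\title{Adelic Openness for Anderson Motives\\ in Special Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Devic and Pink described the adelic Galois image of a Drinfeld module of special characteristic over a finitely generated field, up to commensurability. We do this for every semisimple Anderson $A$-motive of special characteristic, with no condition on its dimension, weights, endomorphisms or monodromy group, and for every~$p$. We deduce an independence criterion for several Drinfeld modules, and we show that no description of the same kind exists without semisimplicity.
\end{abstract}

\tableofcontents

\section{Introduction and overview}

\subsection{Main result}

Fix a global function field $F$ of characteristic $p$, a place $\infty$ of $F$, and a finite subfield $\FF_q\subset F$. Write $A\subset F$ for the ring of functions with no pole other than~$\infty$. Let $K$ be a finitely generated extension of $\FF_q$ and $k$ the algebraic closure of $\FF_q$ in $K^\sep$. Put $G_K:=\Gal(K^\sep/K)$ and $G_K^\geom:=\Gal(K^\sep/Kk)$.

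Let $M$ be an $A$-motive of rank $r$ over $K$ of special characteristic $\pp_0$ (see \cite{And}, \cite{Sta}). In particular $M$ is a finitely generated projective $A\otimes_{\FF_q}K$-module with a Frobenius-semilinear operator $\tau$ whose linearization is invertible away from~$\pp_0$. Its Tate modules $T_\pp(M)$ define a representation
$$\rho_\ad\colon G_K\longrightarrow\prod_{\pp\ne\pp_0}\GL_r(A_\pp).$$

When $M$ comes from a Drinfeld module, Devic and Pink \cite{DP} determined $\rho_\ad(G_K^\geom)$ and $\rho_\ad(G_K)$ up to commensurability. After a suitable change of the ring~$A$, the first group is commensurable to an open compact subgroup of the adelic points of a form of~$\SL_n$.

Two new features appear for other motives. The monodromy group may have several simple factors of arbitrary type. Moreover, one coefficient ring no longer suffices. For example, take the motive of a non-isotrivial Drinfeld $\FF_p[t]$-module of characteristic $(t)$ and add its pullback under $t\mapsto t^\ell$, for a prime $\ell\ne p$. The same group then acts through two embeddings $\FF_p(t)\to F$ that agree on no infinite subfield. We will show that, for semisimple motives, nothing more complicated happens.

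For a global field $E$ and a finite set of places $S$, let $\AAA_E^S$ be the ring of adeles away from~$S$. The abstract form of our result is the following.

\begin{thm}\label{main1}
Let $M$ be an $A$-motive of special characteristic over $K$ that is semisimple up to isogeny. Then there exist finitely many global function fields $E_j$, non-empty finite sets $S_j$ of places of $E_j$, and simply connected absolutely almost simple groups $\tilde H_j$ over $E_j$, such that an open subgroup of $\rho_\ad(G_K^\geom)$ is the quotient of an open compact subgroup of $\prod_j\tilde H_j(\AAA_{E_j}^{S_j})$ by a central subgroup.
\end{thm}

To say how this group acts, let $M$ be arbitrary. Let $F'$ be a finite extension of $F$ over which the composition factors of $M$ are absolutely simple, and let $M'$ be their direct sum. For each place $v\nmid\pp_0\infty$ of $F'$, let $\rho_v$ be the representation on the rational Tate module of $M'$, and let $G_v$ be the identity component of the Zariski closure of $\rho_v(G_K)$. Put $\rho'_\ad:=(\rho_v)_v$. If $M$ is semisimple, then $\rho'_\ad$ and $\rho_\ad$ have the same kernel, so their images are identified (see Subsection~\ref{setup}).

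\begin{thm}\label{main2}
Let $M$ be any $A$-motive of special characteristic over $K$. For a suitable choice of $F'$ there exist
\begin{itemize}
\item global function fields $E_j$ and simply connected absolutely almost simple groups $\tilde H_j$ over $E_j$, indexed by a finite set $J$,
\item a finite set $I$, a surjection $I\to J$, $i\mapsto j(i)$, and embeddings $\sigma_i\colon E_{j(i)}\to F'$,
\item for every place $v\nmid\pp_0\infty$ of $F'$ an isogeny
$$\psi_v\colon\ \prod_{i\in I}\tilde H_{j(i)}\times_{E_{j(i)},\sigma_i}F'_v\ \longrightarrow\ G_v^\der,$$
\item an automorphism $c$ of $M'$ up to isogeny, defined over a finite extension of $K$ and lying in the center of every $G_v$,
\end{itemize}
with the following property. Let $S_j$ be the set of places of $E_j$ that lie below no such $v$ under any $\sigma_i$ with $j(i)=j$. Let $\KK\subset\prod_j\tilde H_j(\AAA_{E_j}^{S_j})$ be any open compact subgroup, and let $\psi\colon\KK\to\prod_vG_v(F'_v)$ be induced by the $\sigma_i$ and~$\psi_v$. Then
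\begin{enumerate}
\item[(a)] $\rho'_\ad(G_K^\geom)$ is commensurable to $\psi(\KK)$, and
\item[(b)] $\rho'_\ad(G_K)$ is commensurable to $\overline{\langle c\rangle}\cdot\psi(\KK)$.
\end{enumerate}
\end{thm}

The fields $E_j$ can be read off from Frobenius elements. The set $I$ indexes the simple factors of the monodromy group. The field $E_j$ is purely inseparable over the field generated by the adjoint traces of Frobenius in a group isogenous to one of these factors. Two factors belong to the same $j$ precisely when their traces are matched by a field embedding and an isogeny (Definition~\ref{relateddef}).

Our results are new already for direct sums of Drinfeld modules, where they lead to the following criterion.

\begin{thm}\label{main3}
For $1\le i\le m$ let $\phi_i$ be a Drinfeld $A_i$-module over $K$ of rank $r_i\ge2$ and of special characteristic $\pp_{0,i}$. Assume that $\End_{K^\sep}(\phi_i|B)=A_i$ for all integrally closed infinite subrings $B\subset A_i$. Then the following are equivalent:
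\begin{enumerate}
\item[(a)] The joint image of $G_K^\geom$ is commensurable to $\prod_i\prod_{\pp\ne\pp_{0,i}}\SL_{r_i}(A_{i,\pp})$.
\item[(b)] For $i\ne i'$, no isomorphism $A_i\cong A_{i'}$ makes $\phi_i$ and $\phi_{i'}$ isogenous over $K^\sep$.
\end{enumerate}
\end{thm}

For a non-semisimple motive, Theorem \ref{main2} determines the image of $\rho_\ad$ only modulo a nilpotent normal subgroup. One might hope to recover the rest by allowing arbitrary algebraic groups $\tilde H_j$ and arbitrary homomorphisms~$\psi_v$. Any such description, applied to a product $\KK$ of local groups, would imply:
\begin{itemize}
\item[$(*)$] \emph{An open subgroup of $\rho_\ad(G_K^\geom)$ is topologically generated by pairwise commuting subgroups, each of which acts trivially on almost all $T_\pp(M)$.}
\end{itemize}
This is false in general, so the semisimplicity hypothesis is needed.

\begin{prop}\label{counter}
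For every $p$ there exists an $\FF_p[t]$-motive of rank $3$ and characteristic $(t)$ over $\FF_p(z)$ for which $(*)$ fails.
\end{prop}

As in \cite{DP}, the places $\pp_0$ and $\infty$ are left aside, and we give no explicit bound for the indices.

The theorem of Devic and Pink builds on openness at finitely many primes \cite{P3} and on residual irreducibility \cite{PT}, both proved for Drinfeld modules. For general $A$-motives, Zariski density and semisimplicity at a single prime are due to Tamagawa \cite{Tam} and Stalder \cite{Sta}. Duan and Fang \cite{DF} recently treated a pair of Drinfeld modules of generic characteristic; Theorem~\ref{main3} is a counterpart in special characteristic. For $\ell$-adic systems, results in the spirit of Theorem \ref{main1} were obtained by Cadoret--Hui--Tamagawa \cite{CHT} and B\"ockle--Gajda--Petersen \cite{BGP}. There the residue characteristic tends to infinity. Here it is always~$p$, so that inseparable isogenies and Suzuki and Ree groups must be dealt with at every place.

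\subsection{Outline of the proof}

The order of the steps follows \cite{DP} and Pink's proof of strong approximation \cite{P2}. We first find the residual image at almost every place, then lift it, and finally compare different places.

The main arithmetic input is Theorem \ref{resdense}: at almost all places the residual image satisfies no polynomial equation of bounded degree, other than those of the monodromy group. To prove this we view $M$ as a vector bundle on $X\times U$, where $X$ is a model of $K$ and $U$ is a curve with function field~$F$. Frobenius multiplies degrees on $X$ by~$q$. Hence the $\tau$-stable lines in the fibers over $U$ have bounded degree and form a family of finite type. Such a family is controlled, away from finitely many points of $U$, by its generic fiber.

Now consider one simple factor of the monodromy group. After an isogeny and an inseparable change of coefficients, Pink's theorem on compact subgroups \cite{P1} gives openness over each completion of a single global field~$E$. By Larsen and Pink \cite{LP}, almost all residual images are finite groups of Lie type. Three things could still go wrong: the residual field of definition could be too small, a Suzuki or Ree group could occur, or two residual images could be linked. Each of these produces a point of $U\times U$ at which certain traces of Frobenius agree. Infinitely many such points give a curve, and the curves that can occur are accounted for by the definition of~$E$.

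To lift the residual image we apply Theorem \ref{resdense} again, to the same motive with coefficients restricted to the subfield of $N$-th powers, where $N\ge3$ is a power of $p$. Its residual representation is the original representation modulo the $N$-th power of the maximal ideal. The image contains the rational points of a torus, and density lets us multiply conjugates of this torus until they fill a positive proportion of the group. This replaces the cohomological calculations and trace criteria of \cite{DP}, and it works for all root systems and all~$p$. Generating a finite group from boundedly many algebraic subgroups is an idea familiar from Hrushovski and Pillay \cite{HP}.

\subsection{Structure of the article}

Sections \ref{field} and \ref{local} contain the group theory and do not involve motives. Section~\ref{motives} proves residual density and constructs the fields~$E_j$. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{proof}, without using the main theorem of \cite{DP}. Section \ref{complements} proves Theorem \ref{main3} and Proposition \ref{counter}.

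\section{Subgroups of simple groups over a field}\label{field}

All fields have characteristic $p$. An \emph{adjoint group} is a connected absolutely simple algebraic group $G$ of adjoint type. We write $\tilde G$ for its universal covering and $\tr$ for the trace in its adjoint representation. The commutator map lifts to a morphism $G\times G\to\tilde G$. A split adjoint group is always regarded as a pinned group over $\FF_p$. We write $\Fr$ both for its Frobenius endomorphism and for the $p$-th power map of a field.

\subsection{Isogenies}\label{isog}

We recall some consequences of the isogeny theorem (see \cite{Ste} and \cite[\S1]{P1}). An isogeny of adjoint groups pulls the roots back to multiples $q_\alpha\alpha$ of the roots, where the $q_\alpha$ are powers of~$p$. It is an isomorphism if all $q_\alpha=1$; otherwise the image of its derivative misses a root space. It is injective on points over any field, and it lifts to the universal coverings.

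Over an algebraically closed field, every such isogeny is the composite of an inner automorphism with $\nu\circ\Fr^m$, where $\nu$ is defined over $\FF_p$, respects the pinnings, and has non-zero derivative. We call these $\nu$ \emph{primitive}. There are finitely many between two given groups: the diagram automorphisms and the non-standard isogenies in characteristic $2$ and~$3$. Every isogeny $\nu$ over $\FF_p$ has a complement $\nu'$ for which $\nu'\circ\nu$ is a power of $\Fr$.

\begin{lem}\label{traces}
Let $G$ be an adjoint group over an algebraically closed field $\Omega$. Let $\rho,\rho'\colon\Gamma\to G(\Omega)$ be homomorphisms with Zariski dense image such that $\tr\rho=\tr\rho'$. Then $\rho'=\beta\circ\rho$ for an automorphism $\beta$ of $G$.
\end{lem}

\begin{proof}
The Zariski closure $P$ of the image of $(\rho,\rho')$ is a proper subgroup of $G\times G$, because $\tr$ is not constant. As $G(\Omega)$ is simple, Goursat's lemma shows that both projections $P\to G$ are bijective. So $P$ is almost simple and they are isogenies. On a maximal torus of $P$, the pullback of $\tr$ under an isogeny is $\operatorname{rank}(G)+\sum_\alpha e^{q_\alpha\alpha}$. By linear independence of characters the two projections have the same multipliers~$q_\alpha$. Since $G$ is adjoint, they differ by an automorphism.
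\end{proof}

\subsection{Finite groups of Lie type}\label{finite}

Let $G\subset\GL_n$ be an algebraic group over $k$. We call a subset of $G(k)$ \emph{$D$-dense} if every polynomial of degree $\le D$ in the matrix entries that vanishes on it vanishes on $G(k)$. Adjoint groups are embedded by their adjoint representation.

Fix finitely many root systems, and let $H$ be an adjoint group of one of these types over a finite field $\kappa\subset k$. We use the following standard facts, valid when $|\kappa|$ is large.
\begin{enumerate}
\item[(F1)] The group $\tilde H(\kappa)$ is perfect, and its image $S\subset H(\kappa)$ is simple and equal to the derived group of $H(\kappa)$. The orders of $S$ and $H(\kappa)$ equal $|\kappa|^{\dim H}$ up to bounded factors. Given $D$, for large $|\kappa|$ the group $S$ is $D$-dense and $\tilde H(\kappa)$ has no proper subgroup of index $\le D$.
\item[(F2)] Any isomorphism between two such simple groups $S\subset H(\kappa)$ and $S'\subset H'(\kappa')$ is induced by an isogeny $H_k\to H'_k$.
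\end{enumerate}
For the structure, isomorphisms and automorphisms of these groups see \cite[\S\S2.2, 2.5]{GLS}. The density in (F1) follows by counting points.

\begin{thm}[{Larsen--Pink \cite[Theorems 0.5, 0.6]{LP}}]\label{LP}
For every adjoint group $G$ over $k$ there exists $D$ with the following property. For every $D$-dense finite subgroup $\Delta\subset G(k)$ there is an isogeny $\Phi\colon G\to G$, whose group of fixed points $G^\Phi$ is finite, such that $(G^\Phi)^\der\subset\Delta\subset G^\Phi$.
\end{thm}

\section{Subgroups of simple groups over a local field}\label{local}

For a compact subgroup $\Gamma$ of a product of groups $G_i(L_i)$, where $G_i$ is an adjoint group over a local field $L_i$, we let $\tilde\Gamma\subset\prod_i\tilde G_i(L_i)$ be the closed subgroup generated by the lifted commutators of elements of~$\Gamma$. It is normalized by~$\Gamma$.

\subsection{Minimal models}

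\begin{thm}[{Pink \cite[Theorem 0.2 and \S\S3, 7]{P1}}]\label{pink}
Let $G_i$ be finitely many adjoint groups over local fields $L_i$. Let $\Gamma\subset\prod_iG_i(L_i)$ be a compact subgroup whose image in each $G_i$ is Zariski dense. Then there exist
\begin{itemize}
\item a closed subring $L\subset\prod_iL_i$ that is a product of local fields and over which $\prod_iL_i$ is finite,
\item a group $H$ over $L$ whose fibers are adjoint groups, and
\item isogenies $\varphi_i\colon H\times_LL_i\to G_i$ with non-zero derivative,
\end{itemize}
such that $\Gamma$ is the image of a subgroup $\Gamma_0\subset H(L)$ for which $\tilde\Gamma_0$ is open in $\tilde H(L)$. The ring $L$ is unique, and $(H,(\varphi_i))$ is unique up to unique isomorphism.
\end{thm}

We call these data the \emph{minimal model} of $\Gamma$. By uniqueness they do not change when the $L_i$ are replaced by finite extensions.

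\subsection{Successive approximation}

Fix a root system. Let $H$ be an adjoint group of this type over a finite field $\kappa\subset k$, put $O:=\kappa[[\varpi]]$, and let $\hh$ be the Lie algebra of $\tilde H$. The kernels $C_i$ of $\tilde H(O)\to\tilde H(O/\varpi^i)$ satisfy $C_i/C_{i+1}\cong\hh$ for $i\ge1$. Let $S$ be the simple quotient of $\tilde H(\kappa)$ from (F1).

\begin{lem}\label{normal}
If $|\kappa|$ is large, any closed normal subgroup of $\tilde H(O)$ that surjects to $S$ is equal to $\tilde H(O)$. In particular $\tilde H(O)$ is topologically perfect.
\end{lem}

\begin{proof}
Such a subgroup surjects to the perfect group $\tilde H(\kappa)$. Taking commutators with $C_i$, we see that its $i$-th graded piece contains $gY-Y$ for all $g\in\tilde H(\kappa)$ and $Y\in\hh$. So it suffices to show that every $\tilde H(\kappa)$-invariant linear form on $\hh$ is zero.

By (F1) such a form is invariant under $\tilde H_k$. It therefore vanishes on the root vectors $Y_\alpha$. Let $x_\alpha$ parametrize the root subgroup. The element $\operatorname{Ad}(x_\alpha(1))Y_{-\alpha}$ equals $\pm d\alpha^\vee$ plus a combination of root vectors. Thus the form also vanishes on the $d\alpha^\vee$. These span the Lie algebra of the maximal torus, because $\tilde H$ is simply connected.
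\end{proof}

\begin{lem}\label{frattini}
Any closed subgroup $\Delta\subset\tilde H(O)$ that surjects to $\tilde H(O/\varpi^3)$ is equal to $\tilde H(O)$.
\end{lem}

\begin{proof}
Suppose that $\Delta$ surjects to $\tilde H(O/\varpi^i)$ for some $i\ge3$. The commutator of two elements of $C_1$ is determined modulo $C_{i+1}$ by their classes modulo $C_i$. Hence $\Delta C_{i+1}\supset[C_1,C_1]$, and it suffices to prove that $C_i\subset[C_1,C_1]C_{i+1}$.

The image of $[C_1,C_{i-1}]$ in $C_i/C_{i+1}$ is $[\hh,\hh]$. Over $k$ this subspace contains all $d\alpha^\vee$, and it contains $Y_\alpha$ unless $\alpha$ is divisible by $p$ in the weight lattice. That happens only if $p=2$ and $\alpha$ is a long root of type $C_n$, where we include $C_1=A_1$. In this case $H$ is split, and the missing root spaces are supplied by the identity
$$\bigl[\alpha^\vee(1+\varpi),\,x_\alpha(b\varpi^{i-2})\bigr]=x_\alpha(b\varpi^i)\qquad(b\in\kappa).\qedhere$$
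\end{proof}

\subsection{A density criterion}

Fix $N\ge3$. Let $H_N$ and $\tilde H_N$ be the Weil restrictions from $O/\varpi^N$ to $\kappa$ of $H$ and $\tilde H$. The first group acts on the second. We embed $H_N$ by its action on $\operatorname{Lie}(H)\otimes O/\varpi^N$.

\begin{prop}\label{jets}
There exists $D$ such that the following holds whenever $|\kappa|$ is large. Let $\Gamma\subset H(O)$ be a closed subgroup such that
\begin{enumerate}
\item[(a)] $\tilde\Gamma$ surjects to $\tilde H(\kappa)$, and
\item[(b)] the image $\Gamma_N$ of $\Gamma$ in $H_N(\kappa)$ is $D$-dense in an algebraic subgroup of $H_{N,k}$ that contains the image of $\tilde H_{N,k}$.
\end{enumerate}
Then $\tilde\Gamma=\tilde H(O)$.
\end{prop}

\begin{proof}
All bounds below depend only on $p$, $N$ and the root system, which determine $H_N$ and $\tilde H_N$ over~$k$. Let $\Delta$ be the image of $\tilde\Gamma$ in $\tilde H_N(\kappa)$, and take a maximal torus $T_0\subset\tilde H\subset\tilde H_N$. The order of $T_0(\kappa)$ is prime to $p$, and the kernel of $\tilde H_N(\kappa)\to\tilde H(\kappa)$ is a $p$-group. By (a) and the Schur--Zassenhaus theorem, $\Delta$ contains $T(\kappa)$ for some $\tilde H_N(\kappa)$-conjugate $T$ of $T_0$. It then contains ${}^\gamma T(\kappa)$ for all $\gamma\in\Gamma_N$.

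The conjugates of $T$ generate $\tilde H_{N,k}$. Indeed, the normal subgroup they generate contains all root subgroups of $\tilde H(k[\varpi]/\varpi^N)$, and these generate that group.

We choose $\gamma_1,\gamma_2,\ldots\in\Gamma_N$ recursively. Let $Y_i$ be the Zariski closure of ${}^{\gamma_1}T\cdots{}^{\gamma_i}T$. It is irreducible, and of bounded degree for $i\le\dim\tilde H_N$. The set of $\gamma\in H_N(k)$ with $Y_i\cdot{}^\gamma T\subset Y_i$ is thus defined by equations of bounded degree. If $Y_i\ne\tilde H_N$, it does not contain the image of $\tilde H_N(k)$. By (b), for large $D$ we can pick $\gamma_{i+1}$ outside it, and then $\dim Y_{i+1}>\dim Y_i$.

We obtain a dominant morphism $T^m\to\tilde H_N$ of bounded degree, with $m\le\dim\tilde H_N$, that maps $T(\kappa)^m$ into~$\Delta$. Outside a proper subvariety of $T^m$ of bounded degree, its fibers have dimension $e:=\dim T^m-\dim\tilde H_N$. That subvariety contains at most half of $T(\kappa)^m$ when $|\kappa|$ is large, and each of the remaining fibers has $O(|\kappa|^e)$ rational points. Hence $\Delta$ has bounded index in $\tilde H_N(\kappa)$.

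It follows that $\Delta$ contains a normal subgroup of bounded index. This subgroup surjects to $S$ by (F1), so it is all of $\tilde H_N(\kappa)$ by Lemma \ref{normal}. Now apply Lemma~\ref{frattini}.
\end{proof}

\section{Preliminary results on motives}\label{motives}

\subsection{Tate modules}\label{tate}

We need to vary the coefficients, so we now let $F$ be any global function field containing $\FF_q$. Let $U=\Spec B$ be a dense affine open subset of its smooth projective curve. Let $\sigma$ be the endomorphism of $B\otimes_{\FF_q}K$ that is the identity on $B$ and the $q$-th power map on~$K$. A \emph{motive over $(F,U)$} is a finitely generated projective $B\otimes_{\FF_q}K$-module $M$ with an isomorphism $\tau\colon\sigma^*M\to M$. An $A$-motive of characteristic $\pp_0$ gives one with $U=\Spec A\smallsetminus\{\pp_0\}$.

Let $\Lambda$ be a $B$-algebra of finite cardinality. Taking $\tau$-invariants over $K^\sep$ is a tensor equivalence from such modules over $\Lambda\otimes K$ to representations of $G_K$ on finite projective $\Lambda$-modules; see \cite[Proposition 4.1.1]{Katz}. In the limit we obtain the Tate module $T_v(M)$ over the completed local ring $O_v$ at each closed point $v\in U$. We put $V_v(M):=T_v(M)\otimes F_v$ and write $\rho_v$ for the action of $G_K$.

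The following operations have the evident effect on Tate modules: extension of $K$, finite extension of $F$ with $U$ replaced by its inverse image, and restriction of coefficients along a finite map of curves over $\FF_q$. If $\FF_{q^n}$ is embedded in both $F$ and $K$, we may also replace $(q,M,\tau)$ by $(q^n,M\otimes(B\otimes_{\FF_{q^n}}K),\tau^n)$. This does not change the Tate modules.

Using these operations, we assume that $K$ is the function field of a smooth, affine, geometrically connected variety $X$ over $\FF_q$ with a point $x\in X(\FF_q)$, and that $M$ and the isomorphism $\tau$ extend to $X\times U$. Then all $\rho_v$ factor through $\pi_1(X)$.

\subsection{Monodromy groups}\label{monodromy}

Consider the category of coherent sheaves $N$ on $X_F$ with an isomorphism $\sigma^*N\to N$. The Fitting ideals of $N$ are fixed by $\sigma^*$, which multiplies orders of vanishing by at least~$q$. So $N$ is locally free. Also, every $\sigma$-invariant function on $X_F$ is constant. The category is therefore Tannakian over $F$, and the fiber at $x$ is a fiber functor~$\omega$. Let $\langle M\rangle$ be the Tannakian subcategory generated by $M$, and let $G\subset\GL(\omega M)$ be its group. We call $G$ the \emph{monodromy group} of~$M$.

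By saturation, subobjects correspond to $\tau$-stable subspaces at the generic point of $X_F$. For the same reason every object of $\langle M\rangle$ comes from a motive over $(F,U)$. It extends to $X\times U'$ for some dense open $U'\subset U$. Thus $V_v$ is a fiber functor on $\langle M\rangle$ for every $v\in U$. Its isomorphisms with $\omega\otimes F_v$ form a $G$-torsor $P_v$, and its automorphism group $G_v$ is the twist of $G$ by~$P_v$.

\begin{thm}[Tamagawa, Stalder]\label{dense}
For every $v\in U$ the group $\rho_v(G_K)$ is Zariski dense in~$G_v$.
\end{thm}

\begin{proof}
For $A$-motives, semisimple or not, this is one of the main results of \cite{Sta}. To reduce to that case, choose a non-constant $t\in F$ that vanishes at all places outside $U$ and is a unit at $v$. Shrink $U$ to the locus where $t$ is a unit. The restriction $M_0$ of $M$ to $F_0:=\FF_q(t)$ then comes from an $\FF_q[t]$-motive of characteristic~$(t)$. Let $G_0$ be its monodromy group.

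Restriction maps $\langle M\rangle$ into $\langle M_0\rangle$ and induces a homomorphism $G_0\times_{F_0}F\to G$. In any representation of $G$, an $F$-subspace stable under $G_0$ corresponds to a subobject, and so is stable under $G$. Hence this homomorphism is faithfully flat, and the assertion for $M_0$ implies that for~$M$.
\end{proof}

In particular $G$ is smooth, its formation commutes with finite extensions of $F$, and it becomes connected after a finite extension of~$K$.

Let $\GG$ be the closure of $G$ over $U$. Specialization at a geometric point above $x$ identifies $T_v$ with $\omega$ over the completed maximal unramified extension of $O_v$, compatibly with tensor constructions and submotives. So for almost all $v$ the torsor $P_v$ comes from a $\GG$-torsor over~$O_v$. Choosing a point of its special fiber, we get a residual representation $\bar\rho_u\colon G_K\to\GG_u(k)$ for each $u\in U(k)$ above~$v$.

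If $G$ is connected, almost all of these torsors are trivial by Lang's theorem. The remaining $P_v$ become trivial after a finite separable extension of~$F$. We then view $\rho_v$ as a homomorphism to $G(F_v)$, with image in $\GG(O_v)$ for almost all~$v$.

For a closed point $y\in X$ and $N\in\langle M\rangle$, the characteristic polynomial of $\Frob_y$ on $V_v(N)$ is that of $\tau^{-\deg y}$ on the fiber of $N$ at $y$. So it has coefficients in $B$ and does not depend on~$v$. By the Chebotarev density theorem, the conjugates of the $\Frob_y$ are dense in $\pi_1(X)$.

\subsection{Abelian quotients}

\begin{prop}\label{abelian}
There exists an open subgroup of $G_K^\geom$ whose image under every $\rho_v$ lies in the derived group of the identity component of~$G_v$.
\end{prop}

\begin{proof}
We may enlarge $K$, $F$ and $\FF_q$, so assume that $G$ is connected. A quotient $G\to\mathbb G_a$ would give an object with a basis satisfying $\tau e_1=e_1$ and $\tau e_2=e_2+(\sum b_i\otimes f_i)e_1$. This object splits after adjoining roots of the polynomials $Z^q-Z+f_i$ to $K$. Its Galois image is thus finite, contradicting Theorem~\ref{dense}. Since this applies over every finite extension of $F$, the group $G/G^\der$ is a torus. We may assume that it is split, which reduces us to a motive $N$ of rank one.

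Let $C$ be the projective curve of $F$. We may assume that it is geometrically connected and that the points outside $U$ are rational over $\FF_q$. Extend $N$ to a line bundle on $C_K$. Then $\sigma^*N\cong N(Z)$ for a divisor $Z$ supported outside~$U$. As the Lang map on each component of $\Pic_C$ has finite fibers, the class of $N$ is defined over a finite field. After a further extension, $N$ comes from a line bundle on $C$, and $\tau=(b\otimes f)\sigma$ with $b\in F^\times$ and $f\in K^\times$. Over $K(f^{1/(q-1)})$ the motive is then defined over $\FF_q$, so the geometric Galois group acts trivially on all its Tate modules.
\end{proof}

\subsection{Residual density}

\begin{lem}\label{lines}
Let $N\in\langle M\rangle$. For almost all $u\in U(k)$, every line in $(\omega N)_u$ that is stable under $\bar\rho_u(G_K)$ is stable under $\GG_u$.
\end{lem}

\begin{proof}
Shrink $U$ so that $N$ and $\tau$ extend to $X\times U$. By Subsection \ref{tate}, a Galois stable line corresponds to a $\tau$-stable line subbundle $\mathcal L\subset N_u$ on $X_k$. We must show that its fiber at $x$ is stable under $\GG_u$.

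Write $N$ as a direct summand of a free module of rank $n$. We claim that there is a finite dimensional subspace $W\subset\mathcal O(X)$, independent of $u$ and $\mathcal L$, such that $\mathcal L$ has a section in $(W\otimes k)^n$ that does not vanish at $x$. This is clear if $\dim X=0$.

Otherwise choose a normal projective compactification $\bar X$ such that $\bar X\smallsetminus X$ is the support of a very ample divisor $Z$. For a non-zero vector $s=(s_1,\ldots,s_n)$ of rational functions on $\bar X_k$, put
$$h(s):=-\deg_Z\bigl(\min\nolimits_i\operatorname{div}(s_i)\bigr).$$
This depends only on the line spanned by $s$, and it satisfies $h(\sigma s)=q\,h(s)$. The inverse of $\tau$ is given by a matrix $\Theta$ over $\mathcal O(X)\otimes B$. The poles of its entries along $Z$ are bounded independently of $u$, so that $h(\Theta_us)\le h(s)+c_1$ for a constant $c_1$. If $s$ is a rational section of $\mathcal L$, then $\sigma s$ and $\Theta_us$ are proportional. Therefore
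$$h(s)\le c_1/(q-1).$$
Scale $s$ so that all its entries are regular at $x$ and one of them is $1$. Their common polar divisor has degree $h(s)$ and avoids~$x$. A projective variety of degree $d$ is cut out set-theoretically by forms of degree~$d$. So we can clear the poles of $s$ with a form of bounded degree that does not vanish at $x$. This proves the claim, with $W=H^0(\bar X,\mathcal O(c_2Z))$ for a constant $c_2$.

Now consider the pairs $(u,s)$, where $s$ is a section of $N_u$ with entries in $W$, such that $s(x)\ne0$, $s\wedge\tau s=0$, and the line through $s(x)$ is not stable under $\GG_u$. They form a scheme of finite type over~$U$. A point of its generic fiber over a finite extension $F'$ would give a subobject of $N\otimes F'$ whose fiber is not stable under $G_{F'}$. This is impossible. Hence the scheme lies over finitely many closed points of $U$.
\end{proof}

\begin{thm}\label{resdense}
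For every $D$ and almost all $u\in U(k)$, the group $\bar\rho_u(G_K)$ is $D$-dense in $\GG_u$.
\end{thm}

\begin{proof}
The functions on $G$ given by polynomials of degree $\le D$ form a representation $R$ under right translation. For almost all $u$ it specializes to the corresponding space $R_u$ for $\GG_u$. The subspace of $R_u$ of functions vanishing on $\bar\rho_u(G_K)$ is stable under $\bar\rho_u(G_K)$. By Lemma \ref{lines} applied to the exterior powers of $R$, it is stable under $\GG_u$ for almost all $u$. Its elements vanish at the identity, and hence everywhere.
\end{proof}

\subsection{Inseparable descent}

By a \emph{system} $\rho=(\rho_v)_{v\in U}$ we mean the family of homomorphisms $\rho_v\colon G_K\to G(F_v)$ of a motive whose monodromy group $G$ is a split adjoint group and whose torsors $P_v$ are trivial. We take the motive to be the one given by the adjoint representation of $G$. All our systems will come from finitely many motives by tensor operations and changes of coefficients, so one $X$ serves for all of them.

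If $\nu\colon G\to G'$ is an isogeny over $\FF_p$, then $\nu\rho$ is again a system. For a closed point $y\in X$ we put
$$a_y(\rho):=\tr\rho_v(\Frob_y)\in B.$$
Since $\tr$ is not constant on $G$, some $a_y(\rho)$ is transcendental over $\FF_p$.

Let $(L_v,H_v,\varphi_v)$ be the minimal model of $\rho_v(G_K)$. For a power $N$ of $p$, let $F^N\subset F$ be the subfield of $N$-th powers. Let $G^{[N]}\subset\Res_{F/F^N}G$ be the monodromy group of the motive with coefficients restricted to $F^N$.

\begin{lem}\label{redcrit}
For any $v\in U$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\varphi_v$ is an isomorphism and $F_v/L_v$ is separable.
\item[(b)] For every $N$ the group $G^{[N]}$ contains the image of $\Res_{F/F^N}\tilde G$.
\end{enumerate}
\end{lem}

\begin{proof}
The image in (b) is a normal subgroup of $\Res_{F/F^N}G$. So by Theorem \ref{dense}, condition (b) can be tested on the Zariski closure of $\rho_v(G_K)$ in $\Res_{F_v/F_v^N}G$.

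If (a) holds, then $F_v=L_v\otimes_{L_v^N}F_v^N$. An open subgroup of $\tilde H_v(L_v)$ is Zariski dense in $\Res_{L_v/L_v^N}\tilde H_v$, and hence in its base change $\Res_{F_v/F_v^N}\tilde G$. This gives (b).

Conversely, assume (b) for $N=p$. Over an algebraic closure, $\Res_{F_v/F_v^p}G$ maps onto the tangent group $G\ltimes\operatorname{Lie}G$. The image of our Zariski closure surjects to $G$ and contains all root spaces. If $F_v/L_v$ were inseparable, we would have $L_v\subset F_v^p$. The Zariski closure would then be an image of $H_v$, of dimension only $\dim G$. If $\varphi_v$ were not an isomorphism, the intersection with $\operatorname{Lie}G$ would lie in the image of $d\varphi_v$, which misses a root space. Both are impossible.
\end{proof}

Condition (b) does not involve $v$. So (a) holds for all $v$ if it holds for one, and then we call $\rho$ \emph{reduced}.

\begin{defn}\label{relateddef}
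Let $\rho$, $\rho'$ be systems over $(F,U)$, $(F',U')$ with groups $G$, $G'$. Let $\theta\colon F\to\bar F'$ be a field embedding and $\nu\colon G\to G'$ an isogeny over $\FF_p$. We say that $\rho$ is \emph{related to $\rho'$ via $(\theta,\nu)$} if
$$\theta(a_y(\nu\rho))=a_y(\rho')\quad\text{for all closed points }y\in X.$$
\end{defn}

Take any place of $\bar F'$ that induces places $v\in U$ and $v'\in U'$. By Lemma \ref{traces} and Chebotarev, the condition means that $\rho'_{v'}$ and $\theta\nu\rho_v$ differ by an automorphism of~$G'$. This automorphism is defined over any field containing both completions, because it matches Zariski dense sets of rational points. Using complementary isogenies, and the fact that a power of $\Fr$ can be moved from $\nu$ into $\theta$, we see that being related is an equivalence relation.

\begin{prop}\label{reduce}
For every system $\rho$ over $(F,U)$ there is a reduced system $\rho^\flat$ over some $(F^\flat,U^\flat)$ that is related to $\rho$, in such a way that the same places of $\bar F$ lie above $U^\flat$ and above~$U$.
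\end{prop}

\begin{proof}
Fix $v\in U$. Choose $\nu\colon G\to G'$ such that $\nu\circ\varphi_v$ is, up to isomorphism, the $m$-th relative Frobenius of $H_v$ for some $m$. The minimal model of $\nu\rho_v(G_K)$ then consists of the field $L:=L_v^{p^m}$, the group $H$ obtained by transporting $H_v$ along $L_v\cong L$, and an isomorphism $H\times_LF_v\to G'$.

The separable closure of $L$ in $F_v$ is $F_v^N$ for some power $N$ of $p$. The Zariski closure of $\nu\rho_v(G_K)$ in $\Res_{F_v/F_v^N}G'$ is $H\times_LF_v^N$. By Theorem \ref{dense}, the natural map $G'^{[N]}\times_{F^N}F\to G'$ is therefore an isomorphism. Over a suitable finite separable extension $F^\flat$ of $F^N$, the adjoint representation of $G'^{[N]}$ defines a system $\rho^\flat$. It satisfies Lemma \ref{redcrit}\,(a) at the places above $v$, so it is reduced. It becomes $\nu\rho$ over $F^\flat F$. Hence it is related to $\rho$ via the complement of $\nu$ and the inclusion $F^\flat\subset\bar F$ composed with a power of $\Fr^{-1}$.
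\end{proof}

\begin{lem}\label{lift}
Let $\rho$ be a system. There is an open subgroup of $G_K^\geom$ whose image under every $\rho_v$ lies in the image of $\tilde G(F_v^\sep)\to G(F_v^\sep)$.
\end{lem}

\begin{proof}
Let $N$ be a power of $p$ exceeding the degree of $\tilde G\to G$. Apply Proposition~\ref{abelian} to the restriction of the motive to $F^N$. Put $\Omega:=F_v^\sep$ and write $\Res$ for Weil restriction to $\Omega^N$. Since commutators lift, the elements in question are rational points of the image $Q$ of $\Res\tilde G\to\Res G$. We show that every rational point $g$ of $Q$ lifts to $\tilde G(\Omega)$.

By the Bruhat decomposition we may assume that $g$ lies in a maximal torus $T$. Let $\tilde T\subset\tilde G$ be its inverse image. Then $g$ lies in the image of the algebraic group $\Res\tilde T$. In suitable coordinates $\tilde T\to T$ is given by $(z_i)\mapsto(z_i^{n_i})$. Let $N_i$ be the $p$-part of $n_i$; it divides $N$. The $n_i$-th power map sends $\Res\mathbb G_m$ into the closed subgroup $\Res_{\Omega^{N_i}/\Omega^N}\mathbb G_m$. So the $i$-th coordinate of $g$ lies in $\Omega^{N_i}$. As $\Omega$ is separably closed, it is an $n_i$-th power.
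\end{proof}

\subsection{Field of traces}

Let $\rho$ be a reduced system. Let $E^0\subset F$ be the field generated by the $a_y(\rho)$, and let $E$ be its purely inseparable closure in $F$. Then $F/E$ is finite. It is also separable, since these are function fields in one variable over finite fields. We call $E$ the \emph{field of traces} of~$\rho$.

\begin{prop}\label{completion}
If $w$ is the place of $E$ below $v\in U$, then $L_v=E_w$.
\end{prop}

\begin{proof}
As $\varphi_v$ is an isomorphism, $L_v$ contains the closure $L^0$ of $E^0$. By Chebotarev, $\tr\rho_v$ takes all its values in $L^0$. Suppose that $L_v$ has two distinct $L^0$-embeddings into an algebraic closure. An open subgroup of $\tilde H_v(L_v)$ is Zariski dense in $\Res_{L_v/L^0}\tilde H_v$, and hence in the product of the two conjugates of $\tilde H_v$. But $\tr$ takes the same value on both components of each element of $\rho_v(G_K)$, which is a contradiction. Thus $L_v/L^0$ is purely inseparable. Since $F_v$ is separable over both $L_v$ and $E_w$, each of these is the purely inseparable closure of $L^0$ in $F_v$.
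\end{proof}

\begin{prop}\label{samefield}
Let $\rho$, $\rho'$ be reduced systems that are related via $(\theta,\nu)$ with $\nu$ primitive. Then $\nu$ is an isomorphism, and $\theta$ maps the field of traces $E$ of $\rho$ onto that of $\rho'$. Under this identification, any places $v\in U$ and $v'\in U'$ above the same place $w$ of $E$ yield isomorphic groups $H_v\cong H'_{v'}$ over $E_w$, compatibly with the homomorphisms from~$G_K$.
\end{prop}

\begin{proof}
Choose places $v$, $v'$ that correspond under $\theta$. Then $(\theta L_v,H_v,\nu\varphi_v)$, composed with an automorphism, is a minimal model of $\rho'_{v'}(G_K)$. By uniqueness, $\nu$ is an isomorphism, $\theta L_v=L'_{v'}$, and $H_v\cong H'_{v'}$. In particular $\theta(a_y(\rho))=a_y(\rho')$, so $\theta$ identifies the fields~$E^0$. A purely inseparable extension of $E^0$ is determined by its degree, which is preserved by completion. By Proposition \ref{completion}, $\theta$ therefore identifies the fields of traces.

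Finally, $\theta$ may be replaced by any embedding with the same restriction to $E$. In this way any two places above $w$ can be made to correspond.
\end{proof}

\subsection{Setup}\label{setup}

We return to Theorem \ref{main2}. The kernel of $\rho_\ad(G_K)\to\rho'_\ad(G_K)$ acts on each $V_\pp(M)$ as a normal unipotent subgroup. If $M$ is semisimple, then so is $V_\pp(M)$, by \cite{Sta}. The kernel is then trivial, as asserted in the introduction.

We may replace $K$ by a finite extension and enlarge $F'$. Thus we assume that the monodromy group $G$ of $M'$ is connected and split, and that its torsors $P_v$ are trivial. It has a faithful absolutely semisimple representation, so it is reductive. Write its adjoint group as $\prod_{i\in I}G_i$ with simple factors $G_i$. We obtain systems $\rho_i$ over $F'$, defined at all $v\nmid\pp_0\infty$. Choose reduced systems $\rho_i^\flat$ as in Proposition~\ref{reduce}.

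Let $J$ be the set of classes of related systems among the $\rho_i^\flat$. By Proposition~\ref{samefield}, the members of a class $j$ have a common field of traces $E_j$ and common traces $a_{j,y}\in E_j$. Let $\Sigma_j$ be the set of places of $E_j$ above which some member of the class is defined. Its complement $S_j$ is finite. It is not empty, because it contains the poles of the $a_{j,y}$.

Put $\Sigma:=\coprod_j\Sigma_j$. For $w\in\Sigma_j$ let $E_w$ denote the completion of $E_j$. The minimal models give an adjoint group $H_w$ over $E_w$ and a homomorphism
$$r_w\colon G_K\longrightarrow H_w(E_w)\qquad\text{with}\qquad\tr r_w(\Frob_y)=a_{j,y}.$$
Let $\Gamma\subset\prod_{w\in\Sigma}H_w(E_w)$ be the image of $(r_w)_w$. Let $\KK_w$ be the projection of $\tilde\Gamma$ to $\tilde H_w(E_w)$. It is open and compact by Theorem \ref{pink}.

The relation between $\rho_i^\flat$ and $\rho_i$ gives an embedding $\sigma_i\colon E_{j(i)}\to\bar F'$. We enlarge $F'$ so that it contains all their images. Then $S_j$ is the set described in Theorem~\ref{main2}. For each $v\nmid\pp_0\infty$ lying above $w$ under $\sigma_i$, there is an isogeny $H_w\times_{E_w}F'_v\to G_{i,F'_v}$ that carries $r_w$ to $\rho_{i,v}$. Lift these isogenies to the universal coverings and compose their product with $\prod_i\tilde G_i\to G^\der$. This defines the isogeny $\psi_v$, and hence a homomorphism
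$$\psi\colon\prod_{w\in\Sigma}\tilde H_w(E_w)\longrightarrow\prod_vG^\der(F'_v)$$
with central kernel. A commutator in $G$ depends only on the images in the adjoint group. Therefore
\begin{equation}\label{comm}
\psi(\tilde\Gamma)\ \text{ is the closure of the derived group of }\ \rho'_\ad(G_K).
\end{equation}

\section{Proof of the main result}\label{proof}

We keep the notation of Subsection \ref{setup}. In each class $j$ we fix one reduced system $\rho^j$, over $(F_j,U_j)$ and with group $G^j$. Here a point $u\in U_j(k)$ is any ring homomorphism to $k$, not necessarily $\FF_q$-linear. Thus $\Fr\circ\bar\rho^j_u=\bar\rho^j_{\Fr u}$. Subsections \ref{coinc} to \ref{adelic} apply to any finite family of reduced systems.

\subsection{Coincidences between residual representations}\label{coinc}

\begin{lem}\label{coincidence}
After removing finitely many closed points from each $U_j$, the following holds. Let $u\in U_j(k)$ and $u'\in U_{j'}(k)$, and let $\mu\colon G^j_k\to G^{j'}_k$ be an isogeny with $\mu\circ\bar\rho^j_u=\bar\rho^{j'}_{u'}$. Then $j=j'$, the isogeny $\mu$ is the composite of an automorphism with $\Fr^m$ for some $m$, and $\Fr^mu$ and $u'$ lie above the same $k$-point of the curve of~$E_j$.
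\end{lem}

\begin{proof}
Up to an inner automorphism we have $\mu=\nu\circ\Fr^m$ with $\nu$ primitive. Then $(\Fr^mu,u')$ lies in the closed subset $Z_\nu\subset U_j\times_{\FF_p}U_{j'}$ defined by the equations
$$a_y(\nu\rho^j)\otimes1=1\otimes a_y(\rho^{j'})\qquad\text{for all }y.$$
There are only finitely many such sets. Each side is non-constant for some $y$. So an irreducible component of positive dimension is a curve dominating both factors. Its function field gives an embedding $\theta$ such that $\rho^j$ is related to $\rho^{j'}$ via $(\theta,\nu)$. In that case $j=j'$, and $\nu$ is an automorphism by Proposition \ref{samefield}.

In all other cases $Z_\nu$ is finite, and we remove the closed points below it. In the remaining case $\Fr^mu$ and $u'$ agree on all $a_{j,y}$. These functions generate a field over which $E_j$ is purely inseparable. Hence they separate the $k$-points of the curve of $E_j$ outside a finite set, which we also remove.
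\end{proof}

\subsection{Residual surjectivity at a single place}

\begin{prop}\label{ressurj}
For almost all $w\in\Sigma$, the group $H_w$ extends to a semisimple group scheme over the valuation ring $O_w$, such that $r_w(G_K)\subset H_w(O_w)$ and $\KK_w$ surjects to $\tilde H_w(k_w)$, where $k_w$ is the residue field.
\end{prop}

\begin{proof}
Fix $j$ and drop it from the notation. We may assume that $w$ lies below a place $v\in U$ such that $F_v/E_w$ is unramified and $\rho_v(G_K)\subset G(O_v)$. Choose $u\in U(k)$ above $v$. By Theorem \ref{resdense} we may assume that $\Delta:=\bar\rho_u(G_K)$ is $D$-dense, for any fixed~$D$.

Let $s$ generate $\Gal(F_v/E_w)$. The descent datum on $G_{F_v}$ that defines $H_w$ has the form $\beta\circ s$ with $\beta\in\Aut(G)(F_v)$, and it fixes $\rho_v(G_K)$ pointwise. Thus $\rho_v(G_K)\subset G(O_v)\cap\beta(G(O_v))$. If $\beta$ were not defined over $O_v$, the Cartan decomposition would show that this intersection reduces into a proper parabolic subgroup. For large $D$ this is impossible. So the descent datum is integral, which gives the first two assertions.

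By Theorem \ref{LP} we have $(G^\Phi)^\der\subset\Delta\subset G^\Phi$ for some $\Phi$. In particular $\Phi\circ\bar\rho_u=\bar\rho_u$. By Lemma \ref{coincidence}, $\Phi$ is the composite of an automorphism with $\Fr^m$, and $\Fr^m$ fixes $k_w$. Here $m\ge1$, since an automorphism of $G$ has infinitely many fixed points. So $G^\Phi$ is the group of rational points of a form of $G$ over $\FF_{p^m}\supset k_w$. Comparing orders by (F1), we find that $\Delta$ has bounded index in $H_w(k_w)$. For large $|k_w|$ it therefore contains the image of $\tilde H_w(k_w)$. As that group is perfect, $\KK_w$ surjects to it.
\end{proof}

\subsection{Surjectivity at a single place}

\begin{prop}\label{surj}
For almost all $w\in\Sigma$ we have $\KK_w=\tilde H_w(O_w)$.
\end{prop}

\begin{proof}
Keep the notation of the preceding proof. Write $O_w=k_w[[\varpi]]$. By Hensel's lemma the group scheme $H_w$ comes from its special fiber. Fix a power $N\ge3$ of $p$.

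Since $O_v/\varpi^N=(O_w/\varpi^N)\otimes_{k_w}k_v$, the group $(H_w)_N$ of Proposition \ref{jets} becomes over $k_v$ the special fiber at $v$ of $\Res_{B/B^N}G$. The reduction of $r_w$ modulo $\varpi^N$ is the residual representation of the motive restricted to $F^N$. By Theorem \ref{resdense}, for almost all $v$ its image is $D$-dense in the special fiber of $G^{[N]}$. As $\rho$ is reduced, for almost all $v$ this special fiber contains the image of $(\tilde H_w)_N$. So condition (b) of Proposition \ref{jets} holds. Condition (a) holds by Proposition \ref{ressurj}.
\end{proof}

\subsection{Several places}

For almost all $w$, let $\bar\KK_w\subset H_w(k_w)$ be the simple quotient of $\KK_w$ given by (F1).

\begin{lem}\label{pairs}
There is a finite set $P\subset\Sigma$ such that $\tilde\Gamma$ surjects to $\bar\KK_w\times\bar\KK_{w'}$ for all distinct $w,w'\notin P$.
\end{lem}

\begin{proof}
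If the map is not surjective, then by Goursat's lemma its image is the graph of an isomorphism. Choose points $u$, $u'$ above $w$, $w'$. By (F2) the isomorphism is induced by an isogeny $\mu\colon G^j_k\to G^{j'}_k$.

The image of $G_K$ normalizes the graph. So for every $\gamma\in G_K$, the elements $\mu(\bar\rho^j_u(\gamma))$ and $\bar\rho^{j'}_{u'}(\gamma)$ induce the same automorphism of $\bar\KK_{w'}$. By (F1) the centralizer of $\bar\KK_{w'}$ in $G^{j'}(k)$ is trivial, so these elements are equal. Lemma \ref{coincidence} now shows that $w=w'$.
\end{proof}

\begin{lem}\label{finiteset}
For every finite set $P\subset\Sigma$, the image of $\tilde\Gamma$ in $\prod_{w\in P}\KK_w$ is open.
\end{lem}

\begin{proof}
Let $(L,H,(\varphi_w))$ be the minimal model of the image of $\Gamma$ in $\prod_{w\in P}H_w(E_w)$. It projects to a minimal model at each $w\in P$. By uniqueness, $L\to E_w$ is surjective and $\varphi_w$ is an isomorphism. It remains to see that distinct places belong to distinct factors of $L$.

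Suppose that $w\in\Sigma_j$ and $w'\in\Sigma_{j'}$ belong to the same factor. Then $G^j\cong G^{j'}$, and there is an isomorphism of local fields $E_w\to E_{w'}$ that sends $a_{j,y}$ to $a_{j',y}$ for all $y$. So the two systems are related, and $j=j'$. The isomorphism is then the identity on the $a_{j,y}$, and hence on $E_j$. Therefore $w=w'$.
\end{proof}

\subsection{Adelic openness}\label{adelic}

\begin{thm}\label{open}
The group $\tilde\Gamma$ is open in $\prod_{w\in\Sigma}\KK_w$.
\end{thm}

\begin{proof}
Let $P$ be a finite set outside which Proposition \ref{surj} and Lemmas \ref{normal} and~\ref{pairs} apply. The groups $\KK_{w'}$ for $w'\in P$ have open pro-$p$ subgroups. So they have only finitely many non-abelian finite simple quotients. Choose a finite set $P'\supset P$ such that none of these is isomorphic to $\bar\KK_w$ for any $w\notin P'$.

Fix $w\notin P'$. For a finite set $Q\subset\Sigma\smallsetminus\{w\}$, let $N_Q\subset\KK_w$ be the image of the kernel of $\tilde\Gamma\to\prod_{w'\in Q}\KK_{w'}$. It is a closed normal subgroup.

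Suppose that $N_{\{w'\}}$ has trivial image in $\bar\KK_w$. Then $\tilde\Gamma\to\bar\KK_w$ factors through $\KK_{w'}$. For $w'\in P$ this contradicts the choice of $P'$. For $w'\notin P$ the map would factor through $\bar\KK_{w'}$, contradicting Lemma \ref{pairs}. Hence $N_{\{w'\}}=\KK_w$ by Lemma \ref{normal}.

We have $N_{Q\cup Q'}\supset[N_Q,N_{Q'}]$, and $\KK_w$ is topologically perfect. So $N_Q=\KK_w$ for all $Q$. By compactness $\tilde\Gamma$ contains the factor $\KK_w$. Being closed, it contains $\prod_{w\notin P'}\KK_w$. Lemma \ref{finiteset} for $P'$ finishes the proof.
\end{proof}

\subsection{The global groups}

We use Kottwitz's description of Galois cohomology, which for function fields rests on Harder's theorem \cite{Har}; see \cite{BK}. Let $H$ be an adjoint group over a global function field $E$, with algebraic fundamental group $\pi$. Then $H^1(E_w,H)$ is identified with the coinvariants of $\pi$ under the decomposition group at $w$. A family of local classes, almost all trivial, comes from $H^1(E,H)$ if and only if its sum in the coinvariants under $\Gal(E^\sep/E)$ is zero. In particular, one can prescribe such local classes at all places but one.

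\begin{prop}\label{global}
For every $j$ there is an adjoint group $H_j$ over $E_j$ with isomorphisms $H_j\times E_w\cong H_w$ for all $w\in\Sigma_j$, under which $\prod_{w\in\Sigma_j}\KK_w$ is an open compact subgroup of $\tilde H_j(\AAA_{E_j}^{S_j})$.
\end{prop}

\begin{proof}
Drop $j$ from the notation. The class functions on $G$ are spanned by characters of representations. So $\rho_v(\Frob_y)$ defines an $F$-point $c_y$ of the variety $G/\!\!/G$ of semisimple conjugacy classes, which is independent of $v$. These points are Zariski dense, and the group of diagram automorphisms acts faithfully on $G/\!\!/G$.

For every $s\in\Gal(E^\sep/E)$ the system $\rho$ is related to itself via $(s|F,\mathrm{id})$. Hence there is a unique diagram automorphism $\varepsilon_s$ with $s(c_y)=\varepsilon_s^{-1}(c_y)$ for all $y$. The homomorphism $s\mapsto\varepsilon_s$ defines a quasi-split form $H^*$ of $G$ over $E$. It is the only twist of $G/\!\!/G$ by diagram automorphisms that makes all $c_y$ rational, and the same uniqueness holds over $E_w$. Since $r_w(\Frob_y)\in H_w(E_w)$, each $H_w$ is an inner form of $H^*\times E_w$.

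By Proposition \ref{ressurj} almost all $H_w$ are quasi-split. As $S_j$ is non-empty, there is an inner form $H_j$ of $H^*$ with the required localizations. For almost all $w$, the semisimple group schemes over $O_w$ extending $H_j$ and $H_w$ are quasi-split forms of $G$ with the same outer twist. So we can choose the isomorphism between them over $O_w$. The last assertion then follows from Proposition \ref{surj}.
\end{proof}

\subsection{Geometric and absolute Galois groups}

By Theorem \ref{open} and Proposition \ref{global}, the group $\tilde\Gamma$ is an open compact subgroup of $\prod_j\tilde H_j(\AAA_{E_j}^{S_j})$. Any two such subgroups are commensurable, so it suffices to prove Theorem \ref{main2} with $\KK=\tilde\Gamma$.

Let $\KK^+$ be the product over $w\in\Sigma$ of the inverse images of $r_w(G_K)$ in $\tilde H_w(E_w)$. Its factors are compact, and almost all equal $\tilde H_w(O_w)$. So it contains $\tilde\Gamma$ as a normal subgroup of finite index. Let $n$ be a common multiple of the orders of the scheme-theoretic centers of $G^\der$ and of all $\tilde H_j$. Let $n'$ be its prime-to-$p$ part.

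\begin{lem}\label{powers}
Let $\gamma\in G_K$, and let $g\in\prod_vG^\der(F'_v)$ have the same image in the adjoint group as $\rho'_\ad(\gamma)$. Then $g^{nn'}\in\psi(\KK^+)$. If $r_w(\gamma)$ lifts to $\tilde H_w(E_w^\sep)$ for all $w$, then $g^{n'n'}\in\psi(\KK^+)$.
\end{lem}

\begin{proof}
The obstruction to lifting $r_w(\gamma)$ to $\tilde H_w(E_w)$ lies in the flat cohomology of the center. It is therefore killed by $n$. Its $p$-part is a torsor under an infinitesimal group, which is trivial if it has a point over $E_w^\sep$. So in the second case it is killed by $n'$. Thus $g^n$, respectively $g^{n'}$, is the product of an element of $\psi(\KK^+)$ and a central element of $\prod_vG^\der(F'_v)$. The latter is killed by $n'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}\,(a)]
By \eqref{comm}, the group $\psi(\tilde\Gamma)$ lies in $\rho'_\ad(G_K^\geom)$, and $Q:=\rho'_\ad(G_K)/\psi(\tilde\Gamma)$ is abelian. The image $Q_0\subset Q$ of $\rho'_\ad(G_K)\cap\psi(\KK^+)$ is finite.

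Let $\Pi\subset G_K^\geom$ be an open subgroup that satisfies Proposition \ref{abelian} for $M'$ and Lemma \ref{lift} for all $\rho_i^\flat$. For a reduced system we have $F_v^\sep=E_w^\sep$. So by Lemma~\ref{powers}, the image of $\Pi$ in $Q/Q_0$ is killed by $n'^2$. This image is an abelian quotient of the fundamental group of a finite \'etale covering $X'$ of $X_k$. Since $n'$ is prime to $p$, the group $H^1(X',\mathbb Z/n'^2)$ is finite, and so the image is finite. Hence $\psi(\tilde\Gamma)$ has finite index in $\rho'_\ad(G_K^\geom)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}\,(b)]
Fix a Frobenius element $\gamma=\Frob_x$. The image of $\rho_v(\gamma)$ in the split torus $G/G^\der$ is an $F'$-rational point independent of $v$. After replacing $\gamma$ by a power, this point lifts to an $F'$-rational point $c$ of the connected center of $G$. Being central, $c$ defines an automorphism of $M'$ up to isogeny.

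By Lemma \ref{powers}, some power of $\rho'_\ad(\gamma)c^{-1}$ lies in $\psi(\tilde\Gamma)$. So $\rho'_\ad(\gamma)^e\in c^e\psi(\tilde\Gamma)$ for some $e\ge1$. In particular $\overline{\langle c\rangle}$ is compact. The element $\gamma^e$ and $G_K^\geom$ topologically generate an open subgroup of $G_K$. With (a) we conclude that $\overline{\langle c^e\rangle}\cdot\psi(\tilde\Gamma)$ has finite index in $\rho'_\ad(G_K)$. It also has finite index in $\overline{\langle c\rangle}\cdot\psi(\tilde\Gamma)$.
\end{proof}

Theorem \ref{main1} follows from Theorem \ref{main2}\,(a) and Subsection \ref{setup}.

\section{Direct sums and extensions}\label{complements}

\subsection{Several Drinfeld modules}

Let $\phi$ be a Drinfeld $A$-module of rank $r$ and characteristic $\pp_0$ with good reduction on $X$. We recall the following facts on the eigenvalues of $\Frob_y$ (see \cite[\S4.12]{Goss} and \cite[\S4.5]{DP}). Their characteristic polynomial is a power of a polynomial that is irreducible over $F_\infty$. Their product generates $\pp_0^\delta$, where $\delta=\deg y/\deg\pp_0$. At $\pp_0$, exactly $h$ of them have valuation $\delta/h$, for some $1\le h\le r$, and the others are units. Their ratios are units at all other places.

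We also use the Tate conjecture for $A$-motives \cite{Tag}, \cite{Tam}: for $\pp\ne\pp_0$, the Galois equivariant maps between rational Tate modules at $\pp$ are obtained from the homomorphisms of motives by tensoring with $F_\pp$.

\begin{proof}[Proof of Theorem \ref{main3}]
An isogeny identifies the rational Tate modules over a finite extension of $K$, so (a) implies (b).

For the converse we may enlarge $K$. Let $F_i$ be the quotient field of $A_i$ and $\infty_i$ its distinguished place. By \cite[Theorem 1.1]{DP}, the projective representation of $\phi_i$ at $\pp$ has minimal model $\PGL_{r_i}$ over $F_{i,\pp}$. So over a separable extension of $F_i$ it defines a reduced system. By \cite[\S4.10]{DP} its field of traces is $F_i$. If no two of these systems are related, then (a) follows from Proposition \ref{surj}, Theorem \ref{open} and Proposition \ref{abelian}. Suppose instead that the systems of $\phi_1$ and $\phi_2$ are related. We show that (b) fails.

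By Proposition \ref{samefield} we have $r_1=r_2=:r$, and we can identify $F_1=F_2=:F$ so that the traces $a_y$ agree. Both characteristics equal the unique pole $\pp_0$ of the non-constant $a_y$. Fix a place $\pp\ne\pp_0,\infty_1,\infty_2$. The two projective representations at $\pp$ differ by an automorphism of $\PGL_r$. Hence there is a character $\chi$ such that
$$V_\pp(\phi_1)\cong V_\pp(\phi_2)\otimes\chi,\qquad\text{or}\qquad r\ge3\ \text{ and }\ V_\pp(\phi_1)\cong V_\pp(\phi_2)^\vee\otimes\chi.$$
So for every $y$ the eigenvalues $\alpha_l$ and $\beta_l$ of $\Frob_y$ for $\phi_1$ and $\phi_2$ satisfy $\alpha_l=\lambda\beta_l^{\pm1}$ for some $\lambda\in\bar F$, with the sign given by the case.

Assume that $\infty_1\ne\infty_2$. Then $\infty_1$ is a prime of $A_2$, at which the image for $\phi_2$ contains an open subgroup of $\SL_r$. By Chebotarev there is a $y$ for which the $\beta_l$ are distinct, lie in $F_{\infty_1}$, and satisfy $\sum\beta_l^{\pm1}\ne0$. Then $\lambda=\sum\alpha_l/\sum\beta_l^{\pm1}$ lies in $F$. The $\alpha_l$ are thus distinct elements of $F_{\infty_1}$, contradicting the irreducibility recalled above. Therefore $A_1=A_2=:A$.

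The determinants of Frobenius for any two Drinfeld $A$-modules of characteristic $\pp_0$ differ by an element of the finite group $A^\times$. So their determinant characters agree on an open subgroup. In the first case it follows that $\chi$ has finite order. By the Tate conjecture, $\phi_1$ and $\phi_2$ are then isogenous over $K^\sep$.

It remains to exclude the second case. Choose $y$ with $a_y$ non-constant, and let $h_1$, $h_2$ be the numbers $h$ for $\phi_1$, $\phi_2$. Both are less than $r$. Comparing valuations at $\pp_0$ gives $h_2=r-h_1$ and $\delta/h_1=\delta/h_2$. So $r=2h$ with $h:=h_1\ge2$.

Take a supersingular Drinfeld $A$-module $\phi_0$ of rank $h$ over a finite field, with the same characteristic. Its endomorphism algebra is a central division algebra over $F$ of dimension $h^2$. An open subgroup of $G_K$ acts on $V_\pp(\phi_0)$ by a scalar character $\chi_0$. Both $\chi^r$ and $\chi_0^r$ agree with the square of the determinant on an open subgroup. So after enlarging $K$ we have $\chi=\chi_0$, and
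$$V_\pp(\phi_2)^\vee\otimes V_\pp(\phi_0)\cong V_\pp(\phi_1)^{\oplus h}.$$
By the Tate conjecture the corresponding motives are isogenous. Hence a division algebra of dimension $h^2$ embeds into the algebra of $h\times h$ matrices over $F$. This is impossible for $h\ge2$.
\end{proof}

\subsection{A non-semisimple motive}

\begin{proof}[Proof of Proposition \ref{counter}]
Let $K=\FF_p(z)$ and $B=\FF_p[t,t^{-1}]$, and let $\hat B=\prod_{\pp\ne(t)}A_\pp$ be the profinite completion of $B$. Fix a prime $\ell\ne p$, and let $s$ be the endomorphism $t\mapsto t^\ell$ of $B$ and of $\hat B$. Let $M$ be the motive whose Tate module modulo an ideal $(f)\subset B$ consists of the solutions $Y\in(B/f\otimes K^\sep)^3$ of
$$\sigma(Y)=\begin{pmatrix}t^{\ell+1}&tz&0\\0&t&z\\0&0&1\end{pmatrix}Y.$$

First consider the motive $N$ defined by the lower right $2\times2$ block. The group $G_K^\geom$ acts on its adelic Tate module by matrices $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$. We claim that $a$ takes every value in $\hat B$. Let $f=\sum f_it^i$ be monic of degree $d$ with $f_0\ne0$. Then $a$ modulo $f$ describes the Galois action on the solutions $\eta=\sum_{i<d}\eta_it^i$ of $\sigma\eta=t\eta+z$. In coordinates this equation reads
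$$\eta_{i-1}=\eta_i^p+f_i\eta_{d-1}\quad(1\le i<d),\qquad z=\eta_0^p+f_0\eta_{d-1}.$$
The resulting covering of the $z$-line is an affine line with coordinate $\eta_{d-1}$. It is geometrically connected, which proves the claim.

The upper left block defines the pullback of $N$ under $s$, twisted by a motive of rank one over $\FF_p$. So in a suitable basis, $G_K^\geom$ acts on the adelic Tate module of $M$ by unipotent upper triangular matrices with superdiagonal $(s(a),a)$. Two such matrices commute only if $a\,s(a')=a'\,s(a)$.

Suppose that $(*)$ holds, with subgroups $\Gamma_\lambda$. Let $\mathfrak a_\lambda\subset\hat B$ be the set of values of $a$ on $\Gamma_\lambda$. Each $\mathfrak a_\lambda$ is supported at finitely many primes, and together they topologically generate an open subgroup of $\hat B$. Choose $\zeta_n\in k^\times$ of order $\ell^n$ with $\zeta_{n+1}^\ell=\zeta_n$, and consider the evaluation maps
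$$e_n\colon\hat B\to k^2,\qquad a\mapsto\bigl(a(\zeta_{n+1}),a(\zeta_n)\bigr).$$
For $\lambda\ne\lambda'$, the commutation relation shows that every vector of $e_n(\mathfrak a_\lambda)$ is linearly dependent with every vector of $e_n(\mathfrak a_{\lambda'})$. On the other hand, the $\zeta_n$ lie above distinct primes. So for large $n$ the sets $e_n(\mathfrak a_\lambda)$ together span $k^2$.

It follows that for large $n$ exactly one index $\lambda_n$ has $e_n(\mathfrak a_{\lambda_n})\ne0$, and that $e_n(\mathfrak a_{\lambda_n})$ spans $k^2$. Then $\mathfrak a_{\lambda_n}$ does not vanish at $\zeta_{n+1}$, which forces $\lambda_{n+1}=\lambda_n$. Thus a single $\mathfrak a_\lambda$ is non-zero at infinitely many primes. This contradiction shows that $(*)$ fails.
\end{proof}

\end{document}
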